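\documentclass[oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\wh}{\widehat}

\title[Lagrangian concordances to and from the unknot]{Hyperbolic Legendrian knots Lagrangian concordant to and from the unknot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that infinitely many hyperbolic Legendrian knots are Lagrangian concordant both to and from the standard Legendrian unknot. This answers a question of Cornwell, Ng, and Sivek. More generally, the trivial cylinder over any Legendrian link is Hamiltonian isotopic to a concatenation of two concordances through a hyperbolic link, and infinitely many hyperbolic links occur. Hence every exact Lagrangian filling has hyperbolic Legendrian cross-sections up to isotopy. The proof presents the $4$-ball by a pair of Weinstein handles and moves the attaching circle by a Lagrangian concordance. It also produces infinitely many hyperbolic integral homology spheres of contact type in $\bbR^4$.
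\end{abstract}

\maketitle

\section{Introduction}

A Legendrian link in the standard contact sphere $(S^3,\ker\alpha)$ is a link on which $\alpha$ vanishes. An exact Lagrangian cobordism from $\Lambda_-$ to $\Lambda_+$ is an exact Lagrangian surface in $\big(\bbR_t\times S^3,d(e^t\alpha)\big)$ that agrees with $\bbR\times\Lambda_\pm$ for $\pm t\gg0$. It is a filling if $\Lambda_-$ is empty, and a concordance if it is a union of cylinders joining the two ends. When a concordance exists we write $\Lambda_-\prec\Lambda_+$. Section \ref{conc} has the precise conventions.

The basic examples are the decomposable cobordisms of Ekholm, Honda, and K\'alm\'an \cite{EHK}, which are stacks of Legendrian isotopies, saddles and minima. This construction gives the maximal Thurston--Bennequin $(2,n)$ torus link a Catalan number $C_n$ of fillings, and Pan \cite{Pan} proved that no two of them are exact Lagrangian isotopic. The standard unknot $U$ has a single filling \cite{EP}, the Hopf link has exactly two \cite{Tho}, and most other positive torus links have infinitely many \cite{CG}.

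In this paper, we ask which Legendrian links occur as cross-sections of a filling. Inside a decomposable filling, the cross-sections are strongly constrained by the boundary. For example, a decomposable concordance is ribbon, so by Gordon \cite{Gor} it cannot go from a nontrivial knot to $U$. It has been an open problem whether this remains true without decomposability. In the form raised by Cornwell, Ng, and Sivek \cite{CNS}, the question is:
\begin{center}
\emph{Does $U\prec\Lambda\prec U$ force $\Lambda$ to be the unknot?}
\end{center}
The evidence pointed to a positive answer. Chantraine \cite{Cha15} showed that a concordance from $U$ to the knot $m(9_{46})$ cannot be reversed. Strong restrictions on the rulings of $\Lambda$ and of its satellites were found in \cite{CNS}. Wu \cite{Wu} settled the case of closures of $3$-braids, and Chantraine and Legout \cite{CL} excluded a family of pretzel knots that escapes the ruling obstructions. We prove that the answer is negative, and that the same phenomenon occurs for every Legendrian link.

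\begin{thm}[see Theorem \ref{hyp}]\label{main}
Let $\Lambda\subset S^3$ be a nonempty Legendrian link. There are infinitely many smoothly distinct hyperbolic Legendrian links $\Lambda'$ with
$$\Lambda\prec\Lambda'\prec\Lambda .$$
The two concordances can be chosen so that their concatenation is compactly supported Hamiltonian isotopic to $\bbR\times\Lambda$.
\end{thm}

Thus the flat disk filling $U$, and each of the $C_n$ fillings of the $(2,n)$ torus link, can be isotoped to pass through a hyperbolic Legendrian link (Corollary \ref{fillings}). It also follows that no quantity which is monotone under Lagrangian concordance can detect the unknot, or any other link.

The same construction applies to the empty link and gives a result about hypersurfaces in $\bbR^4$. Mark and Tosun \cite{MT} proved that no Brieskorn homology sphere is a hypersurface of contact type in $\bbR^4$. To our knowledge, no homology sphere other than $S^3$ was known to be one.

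\begin{thm}[see Theorem \ref{mazur}]\label{second}
Infinitely many hyperbolic integral homology spheres embed in standard symplectic $\bbR^4$ as hypersurfaces of contact type, each bounding a contractible Weinstein domain there.
\end{thm}

The closest earlier work is by Dimitroglou Rizell and Golovko. Dimitroglou Rizell \cite{DR} discovered that a totally real concordance can be approximated by a Lagrangian one once both ends are stabilized sufficiently often. This was used in \cite{DRG1} to show that $\prec$ is not antisymmetric among stabilized knots, and in \cite{DRG2} to construct non-regular concordances between Whitehead doubles of such knots. The unknot and the $(2,n)$ torus knots are neither stabilized nor Whitehead doubles of heavily stabilized knots, so those constructions do not reach them.

We use the approximation theorem of \cite{DR} as well, but we apply it to the ambient manifold instead of to $\Lambda$. Attach a Weinstein $1$-handle to the ball, and then a $2$-handle along a knot $K$ in $(S^1\times S^2)\setminus\Lambda$. (Such presentations are standard for regular Lagrangians \cite{EGL,CET}.) We choose $K$ so that it is \emph{isotopic} to a cancelling circle if $\Lambda$ is forgotten, but only \emph{homotopic} to one in the complement of $\Lambda$. The first property makes the result a standard ball, in whose boundary $\Lambda$ has become a new link $\Lambda'$. The second, by the concordance light bulb trick \cite{Yil,DNPR}, makes $K$ smoothly concordant to a cancelling circle in the complement of $\Lambda$. Both properties survive any number of stabilizations of $K$, so the concordance can be made Lagrangian. It then embeds the new ball in the old one. This is a four-dimensional analogue of the way Eliashberg and Murphy \cite{EMu} embed flexible Weinstein domains by means of Lagrangian caps.

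\begin{rmk}
We do not estimate how many stabilizations are needed, so we do not identify a smallest knot $\Lambda'$ with $U\prec\Lambda'\prec U$. Also, Theorem \ref{main} produces new cross-sections of given fillings, not new fillings. It says nothing about whether the list of $C_n$ fillings is complete.
\end{rmk}

{\bf Outline.}
Section \ref{Prelim} collects the results we quote from symplectic topology and from $3$-manifold topology. In Section \ref{results}, we prove the version of the approximation theorem that we need and construct the circle $K$. We then deduce Theorem \ref{main}, its consequence for fillings, and Theorem \ref{second}.

\section{Preliminaries}\label{Prelim}

Section \ref{conc} fixes conventions for concordances and Weinstein handles. Section \ref{exc} recalls the tools that we use to make complements hyperbolic.

\subsection{Concordances and Weinstein handles}\label{conc}

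Let $(Y,\xi=\ker\alpha)$ be a contact $3$-manifold, not necessarily compact, and put $\omega=d(e^t\alpha)$ on $\bbR\times Y$. We write $S^1=\bbR/\bbZ$.

\begin{defn}
A {\bf smooth concordance} from a knot $K_-$ to a knot $K_+$ in $Y$ is an embedding $\iota:\bbR\times S^1\to\bbR\times Y$ with $\iota(s,\theta)=(s,K_\pm(\theta))$ for $\pm s\gg0$. A smooth concordance of links is a disjoint union of these. A {\bf Lagrangian concordance} is a smooth concordance between Legendrian links on which $e^t\alpha=df$, where $f$ is constant on the negative end and constant on the positive end.
\end{defn}

For knots, the condition on $e^t\alpha$ just says that the cylinder is Lagrangian. Legendrian isotopic knots are Lagrangian concordant \cite{Cha10}.

Adding a zigzag to a Legendrian knot preserves its smooth type, lowers its contact framing by $1$, and changes its rotation number by $+1$ or $-1$ as we choose. The result of adding $m\geq0$ zigzags is an {\bf $m$-fold stabilization}. A Legendrian isotopy moves the zigzags into any given arc of the knot. Every Legendrian unknot in $\bbR^3$ is a stabilization of $U$ \cite{EF}. Hence the connected sum of $K$ with a Legendrian unknot is a stabilization of $K$.

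Fix an $\omega$-compatible almost complex structure $J$ that preserves $\xi$ and sends $\partial_t$ to the Reeb field. A surface is {\bf totally real} if none of its tangent planes is a complex line. We use Gromov's $h$-principle for such embeddings.

\begin{thm}[{\cite[\S2.4.5]{Gro86}, \cite[Chapter 19]{EMi}}]\label{hp}
Let $\iota$ be an embedding of a surface in an almost complex $4$-manifold that is totally real outside a compact set. Suppose that $d\iota$ is homotopic, with compact support and through injective bundle maps covering $\iota$, to a bundle map with totally real image. Then $\iota$ is isotopic with compact support to a totally real embedding.
\end{thm}

We refer to \cite{CE} for Weinstein domains. The completion of a domain $W$ is denoted by $\wh W$. Its {\bf skeleton} is the union of the stable manifolds of the zeros of the Liouville field. The backward Liouville flow carries any compact subset of $\wh W$ into any neighborhood of the skeleton. We give $\bbR^4$ the radial Liouville form $\lambda_0$ and identify $\bbR^4\setminus\{0\}$ with $\bbR\times S^3$. Then $\bbR\times\Lambda$ is the cone on $\Lambda$ with its vertex removed.

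\begin{thm}[\cite{Gro85,McD,Eli}]\label{ball}
If $W$ is a Weinstein domain whose boundary is diffeomorphic to $S^3$, then there is a symplectomorphism $\wh W\to\bbR^4$ that preserves the Liouville forms outside a compact set.
\end{thm}

\begin{thm}[{\cite[Theorem 12.22]{CE}}]\label{cancel}
Suppose that a Weinstein cobordism has exactly two critical points, of adjacent indices, joined by a unique trajectory along which their stable and unstable manifolds are transverse. Then it is Weinstein homotopic to one without critical points. The homotopy can be taken fixed near the boundary and outside any given neighborhood of the union of the two stable manifolds.
\end{thm}

\subsection{Excellent $3$-manifolds}\label{exc}

Let $M$ be a compact connected orientable $3$-manifold with nonempty boundary, other than a ball. Following Myers, we call $M$ {\bf excellent} if it is irreducible, its boundary is incompressible, and every properly embedded incompressible annulus or torus is boundary parallel.

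\begin{thm}[{\cite[Theorem 1.1 and Lemma 2.1]{Mye}}]\label{myers}
\
\begin{enumerate}
\item In a compact connected orientable $3$-manifold with no spherical boundary component, every knot, and every properly embedded arc, is homotopic relative to its boundary to one with excellent exterior.
\item Let $M_1$ and $M_2$ be excellent, and glue them along a connected subsurface $F$ of their boundaries with $\chi(F)<0$. If $F$ and the closure of $\partial M_i\setminus F$ are incompressible in $M_i$ for $i=1,2$, then $M_1\cup_FM_2$ is excellent.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{Thu79,Thu82}]\label{thurston}
An excellent manifold $M$ whose boundary consists of tori has a complete hyperbolic structure of finite volume on its interior. Fill one boundary torus along a sequence of distinct slopes. Then all but finitely many of the fillings are hyperbolic, and their volumes are strictly less than that of $M$ and converge to it. In particular, they fall into infinitely many homeomorphism types.
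\end{thm}

We also need one specific tangle. In Kinoshita's theta-curve \cite{Kin}, any two of the three edges form an unknot. Its exterior is hyperbolic with totally geodesic boundary \cite{PZ,Ush}, and so it is excellent. Delete from $S^3$ an open regular neighborhood of one edge. This leaves a two-strand tangle in a ball, which we call the {\bf Kinoshita tangle}. Each strand on its own is unknotted, and the exterior of the two strands together is excellent.

\section{Main Results}\label{results}

In Section \ref{circles}, we construct the attaching circles and Lagrangian concordances between them. In Section \ref{proof}, we turn a concordance of attaching circles into a symplectic embedding, and we read off the main theorems from that embedding.

\subsection{Construction of the attaching circles}\label{circles}

The following proposition is essentially the approximation theorem of Dimitroglou Rizell \cite{DR}. We need it in an open contact manifold and starting from a smooth concordance, so we include a proof.

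\begin{prop}\label{approx}
Let $K_-$ and $K_+$ be smoothly concordant Legendrian knots in a contact $3$-manifold $Y$. For every sufficiently large $m$, there is a Lagrangian concordance in $\bbR\times Y$ from an $m$-fold stabilization of $K_-$ to a stabilization of $K_+$.
\end{prop}

We start with two lemmas.

\begin{lem}\label{real}
After stabilizing $K_-$ and $K_+$, there is a totally real concordance between them.
\end{lem}

\begin{proof}
Let $\iota$ be a smooth concordance, with partial derivatives $\iota_s$ and $\iota_\theta$. The rank $3$ bundle $E=\iota^*T(\bbR\times Y)/\bbR\iota_s$ splits as $\bbR J\iota_s\oplus Q$, where $Q$ is the complex line orthogonal to $\iota_s$. Over the ends we have $Q=\xi$, and $E$ is trivialized by $(J\iota_s,\iota_\theta,J\iota_\theta)$. Let $c$ and $e$ be the Euler numbers of $Q$ and of the normal bundle $E/\bbR\iota_\theta$, relative to this trivialization. Both reduce modulo $2$ to the relative class $w_2(E)$, so $c\equiv e\pmod 2$.

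Add a zigzag to one end, and extend $\iota$ by the trace of the corresponding smooth isotopy. This changes $c$ by the change of rotation number, whose sign we may choose. It changes $e$ by $\pm1$, with opposite signs for the two ends. So all four changes $(\pm1,\pm1)$ of $(c,e)$ are available, and we can arrange that $c=e=0$.

Since $c=0$, the bundle $Q$ has a nowhere zero section $v$ equal to $\iota_\theta$ on the ends. In the trivialization $(J\iota_s,v,Jv)$ of $E$, the direction of $\iota_\theta$ is a map $\bbR\times S^1\to S^2$ that is constant outside a compact set. Its degree is $\pm e/2=0$, so it is null-homotopic with compact support. Hence the frame $(\iota_s,\iota_\theta)$ is homotopic with compact support to $(\iota_s,v)$, which spans a totally real plane. Now apply Theorem \ref{hp}.
\end{proof}

Choose standard neighborhoods $h_\pm$ of $K_\pm$, with coordinates $(\theta,y,z)$ and $h_\pm^*\alpha=dz-y\,d\theta$. For $\epsilon>0$, put
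$$N_\epsilon=\{(s,\theta,p,q)\in\bbR\times S^1\times\bbR^2 \mid |p|,|q|<\epsilon e^s\}.$$

\begin{lem}\label{normal}
Let $\iota$ be a totally real concordance from $K_-$ to $K_+$, and give $N_\epsilon$ the form
$$\Omega=\iota^*\omega-d(p\,d\theta+q\,ds).$$
For small $\epsilon$, the map $\iota$ extends to a symplectic embedding $(N_\epsilon,\Omega)\to\bbR\times Y$ which for $\pm s\gg0$ is
\begin{equation}\label{ends}
(s,\theta,p,q)\mapsto\big(s,\,h_\pm(\theta,e^{-s}p,e^{-s}q)\big).
\end{equation}
\end{lem}

\begin{proof}
With $p=e^sy$ and $q=e^sz$ we have $e^s(dz-y\,d\theta)=dq-q\,ds-p\,d\theta$. Since $\iota^*\omega=0$ on the ends, the map \eqref{ends} is symplectic there.

Next we find a Lagrangian complement to each tangent plane $V$ of $\iota$. Let $\kappa$ be the complex antilinear involution that fixes $V$. The quadratic form $w\mapsto\langle\kappa w,w\rangle$ is positive on $V$ and negative on $JV$, so it is nondegenerate of signature $(2,2)$. It changes sign under $J$. Therefore the sum $V'$ of its negative eigenspaces satisfies $JV'=(V')^\perp$, which means that $V'$ is Lagrangian. The plane $V'$ is transverse to $V$ and depends smoothly on $V$. On the ends, $V$ is Lagrangian and its Lagrangian complements form an affine space. So we may modify $V'$ to equal the span of $\partial_y$ and $\partial_z$ for large $|s|$.

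The form $\omega$ identifies $V'$ with $V^*$. Hence there is a tubular neighborhood of $\iota$ with fibers tangent to $V'$, given by \eqref{ends} for large $|s|$, in which $\omega$ agrees with $\Omega$ at all points of $\{p=q=0\}$. The two forms are also equal for large $|s|$. The relative Moser argument corrects this map to a symplectic one on a smaller neighborhood, without changing it for large $|s|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
By the two lemmas, we may work in $(N_\epsilon,\Omega)$. Put $\eta=\epsilon/2$.

{\bf A primitive.} Write $\iota^*\omega=w\,ds\wedge d\theta$. The function $w$ has compact support, and its integral is zero by Stokes' theorem. So $b(s,\theta)=-\int_{-\infty}^sw(\tau,\theta)\,d\tau$ equals $g'(\theta)$ for $s\gg0$, for some function $g$ on $S^1$. Let $\chi$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
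$$\beta=b_1\,d\theta+b_2\,ds:=b\,d\theta-d\big(\chi(s-s_0)g(\theta)\big).$$
This form has compact support, and for large $s_0$ we have
$$\Omega=-d(p\,d\theta+q\,ds+\beta),\qquad |b_2|\leq\eta e^s.$$
Now choose $M>0$ so large that
\begin{equation}\label{M}
|b_1|<M\eta e^s\quad\text{and}\quad|\partial_sb_1|<M\eta e^s .
\end{equation}

{\bf A steep Legendrian arc.} By Legendrian approximation \cite[\S3.3]{Gei}, there is an embedded arc $\gamma=(\gamma_1,\gamma_2,\gamma_3):[0,1]\to\bbR^3$ with the following properties:
\begin{itemize}
\item $\gamma_3'=\gamma_2\gamma_1'$;
\item $\gamma(u)=(u,0,0)$ near $u=0$, and $\gamma(u)=(u,0,M)$ near $u=1$;
\item $\gamma$ is a properly embedded unknotted arc in $[0,1]\times(-1,1)\times\bbR$.
\end{itemize}

{\bf The cylinder.} Let $N$ be a large even integer and $\delta=1/N$. Let $\sigma_k$ be $0$ for even $k$ and $1$ for odd $k$. For $k=0,\dots,N-1$, put
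$$a_k(s)=(-1)^k\eta e^s-\frac1{\delta M}\int_{k\delta}^{(k+1)\delta}b_1(s,\tau)\,d\tau .$$
By \eqref{M},
\begin{equation}\label{amp}
0<|a_k(s)|<\epsilon e^s\quad\text{and}\quad 0<|a_k'(s)|<\epsilon e^s .
\end{equation}
Define the $k$-th strip, with parameters $(s,u)\in\bbR\times[0,1]$, by
\begin{align*}
\theta&=k\delta+\delta\gamma_1(u),\\
f&=\int_{k\delta}^{\theta}b_1(s,\tau)\,d\tau+\delta M\eta\,\sigma_ke^s+\delta a_k(s)\gamma_3(u),\\
p&=a_k(s)\gamma_2(u),\\
q&=\partial_sf-b_2(s,\theta).
\end{align*}
We check five properties.

\begin{enumerate}
\item \emph{The strips fit together smoothly.} Near $u=1$ on the $k$-th strip we have $p=0$ and
$$f=\int_{(k+1)\delta}^\theta b_1(s,\tau)\,d\tau+\delta M\e\,\sigma_{k+1}e^s .$$
This is the formula for the next strip near $u=0$. Since $N$ is even, the last strip also matches the first.

\item \emph{The cylinder lies in $N_\epsilon$.} We have $|p|<\epsilon e^s$ by \eqref{amp}. By \eqref{M} and \eqref{amp}, $|\partial_sf|\leq A\delta e^s$ for a constant $A$ that does not depend on $\delta$. So $|q|<\epsilon e^s$ once $\delta$ is small.

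\item \emph{It is Lagrangian.} The function $\theta$ does not depend on $s$, and $\partial_uf=(b_1+p)\,\partial_u\theta$. Hence $p\,d\theta+q\,ds+\beta$ pulls back to $df$.

\item \emph{It is embedded.} For fixed $s$, the curve $u\mapsto(\theta,p,q)$ on the $k$-th strip is the image of $\gamma$ under a map of the form
$$(x_1,x_2,x_3)\mapsto\big(k\delta+\delta x_1,\ a_k(s)\,x_2,\ \delta a_k'(s)\,x_3+G_{k,s}(x_1)\big).$$
This map is a smooth embedding by \eqref{amp}. The interiors of different strips lie over disjoint $\theta$-intervals. So each slice is an embedded circle, and $s$ is one of the coordinates.

\item \emph{Its ends are cylinders over stabilizations of $K_\pm$.} For large $|s|$ we have $\beta=0$. There
$$y=e^{-s}p=(-1)^k\eta\,\gamma_2(u),\qquad z=e^{-s}q=\delta\eta\big(M\sigma_k+(-1)^k\gamma_3(u)\big),$$
and these do not depend on $s$. By \eqref{ends}, the ends are cylinders over a Legendrian curve in the standard neighborhoods of $K_\pm$. This curve agrees with $\{y=z=0\}$ near $\theta=0$, and elsewhere it is an unknotted arc in the box $(0,1)\times(-\epsilon,\epsilon)^2$. So it is the connected sum of $K_\pm$ with a Legendrian unknot, and hence a stabilization of $K_\pm$.
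\end{enumerate}

This proves the proposition for one value of $m$. Apply Lemma \ref{normal} to the Lagrangian concordance just built. Now $\iota^*\omega=0$, so $(N_\epsilon,\Omega)$ is the symplectization of $\{|y|,|z|<\epsilon\}$. The cylinders over small stabilizations of the circle $\{y=z=0\}$ give all larger values of $m$.
\end{proof}

Smooth concordances will come from the next lemma. It is the concordance light bulb theorem of Yildiz \cite{Yil} and of Davis, Nagel, Park, and Ray \cite{DNPR}, in a slightly more general setting.

\begin{lem}\label{bulb}
Let $K_0$ be a knot in an oriented $3$-manifold $Y$ that meets an embedded $2$-sphere $S$ transversally in one point. Then every knot $K$ homotopic to $K_0$ is smoothly concordant to $K_0$.
\end{lem}

\begin{proof}
The track of a generic homotopy from $K$ to $K_0$ is an immersed concordance with finitely many transverse double points. Let $x$ be one of them. For large $t$, the sphere $\{t\}\times S$ meets the track transversally in a single point $x'$. Join $x$ to $x'$ by an embedded arc in the track that starts on one sheet at $x$ and avoids the other double points. Remove a small disk around $x$ from the other sheet, and one around $x'$ from the sphere. Connect the two boundary circles by the normal circle bundle of the track along the arc. The result is again an immersed concordance from $K$ to $K_0$, and it has one double point fewer. Repeat this with larger values of $t$.
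\end{proof}

From now on, we fix a Legendrian link $\Lambda\subset S^3$. Let $W_0$ be the standard ball with a Weinstein $1$-handle attached away from $\Lambda$. Put $Y=\partial W_0\cong S^1\times S^2$, and let $S\subset Y\setminus\Lambda$ be the belt sphere. We call a knot in $Y\setminus\Lambda$ {\bf cancelling} if it meets $S$ transversally in one point.

\begin{lem}\label{knot}
If $\Lambda$ is nonempty, there is a knot $K\subset Y\setminus\Lambda$ such that
\begin{enumerate}
\item $K$ is isotopic in $Y$ to a cancelling knot;
\item $K$ is homotopic in $Y\setminus\Lambda$ to a cancelling knot;
\item the exterior of $\Lambda\cup K$ in $Y$ is excellent.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a cancelling knot $K_1$. In the exterior of $\Lambda\cup K_1$, choose an arc $a_0$ that misses $S$ and joins the boundary torus of $K_1$ to a boundary torus of $\Lambda$. By Theorem \ref{myers}(1), $a_0$ is homotopic relative to its endpoints to an arc $a$ with excellent exterior $M_1$. Extend $a$ radially until it reaches $K_1$ and $\Lambda$, and let $D\subset Y$ be a regular neighborhood of the extended arc. Then $D$ is a ball that meets each of $K_1$ and $\Lambda$ in one unknotted arc, and $M_1$ is the exterior of $\Lambda\cup K_1\cup D$.

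Identify the ball of the Kinoshita tangle with $D$ so that the first strand becomes $\Lambda\cap D$ and the second strand has the same endpoints as $K_1\cap D$. This is possible because the first strand is unknotted. Let $K$ be obtained from $K_1$ by replacing $K_1\cap D$ with the second strand. That strand is unknotted too, so $K$ is isotopic to $K_1$ in $Y$. This proves (1).

The group $\pi_1(D\setminus\Lambda)$ is generated by $a\mu a^{-1}$, where $\mu$ is a small meridian of $\Lambda$. So in $Y\setminus\Lambda$ we have
$$K\simeq K_1\cdot a\mu^ka^{-1}\simeq K_1\cdot a_0\mu^ka_0^{-1}$$
for some integer $k$. The last loop meets $S$ once, and a small perturbation of it is a cancelling knot. This proves (2).

The exterior of $\Lambda\cup K$ is $M_1\cup_FM_2$, where $M_2$ is the exterior of the Kinoshita tangle and $F\subset\partial D$ is a sphere with four holes. In each $M_i$, the surface $F$ lies on a boundary component of genus two, and its complement there consists of two essential annuli. Since $\partial M_i$ is incompressible, Theorem \ref{myers}(2) applies and proves (3).
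\end{proof}

\subsection{Proof of the main theorem}\label{proof}

For a Legendrian knot $K\subset Y\setminus\Lambda$, let $W(K)$ be $W_0$ with a Weinstein $2$-handle attached along $K$, away from $\Lambda$. We write $\Lambda(K)$ for the link $\Lambda$ regarded as a Legendrian link in $\partial W(K)$. Let $Z(K)\subset\wh W(K)$ be the union of the Liouville trajectories through $\Lambda(K)$. It is a union of Lagrangian cylinders on which the Liouville form vanishes. Inside the original ball it coincides with the cone $\bbR\times\Lambda$. We write $0$ for the center of that ball, so that $Z(K)\cup\{0\}$ is closed.

\begin{lem}\label{top}
If $K$ is cancelling, there is a symplectomorphism $\Phi:\wh W(K)\to\bbR^4$ that is the identity near $0$ and takes $Z(K)$ to $\bbR\times\Lambda$.
\end{lem}

\begin{proof}
Apply Theorem \ref{cancel} to the cobordism between a small round sphere about $0$ and $\partial W(K)$. The stable manifolds of its two critical points miss $Z(K)$. So we get Liouville forms $\lambda^r$ on $\wh W(K)$, for $r\in[0,1]$, that agree with the given form $\lambda^0$ outside a compact set disjoint from $Z(K)\cup\{0\}$. For $\lambda^1$, the only critical point is $0$. The Moser vector field of this family is supported in the same compact set. It gives a symplectomorphism $(\wh W(K),d\lambda^0)\to(\wh W(K),d\lambda^1)$ that is the identity near $Z(K)\cup\{0\}$. The Liouville flow of $\lambda^1$ extends the identity map of the small ball to an isomorphism $(\wh W(K),\lambda^1)\to(\bbR^4,\lambda_0)$. Since $Z(K)$ still consists of trajectories, its image is $\bbR\times\Lambda$.
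\end{proof}

\begin{lem}\label{embed}
Suppose there is a Lagrangian concordance from $K_-$ to $K_+$ in $\bbR\times(Y\setminus\Lambda)$. Then some neighborhood $\calN$ of the skeleton of $\wh W(K_-)$ has a symplectic embedding $j:\calN\to\wh W(K_+)$ that is the identity near $0$ and satisfies
$$j^{-1}\big(Z(K_+)\big)=Z(K_-)\cap\calN .$$
\end{lem}

\begin{proof}
The Liouville flow embeds $(-\infty,0]\times Y$ in $W_0$. Translate the concordance $A$ so that it is cylindrical over $K_+$ for $t\geq-1$. Choose $T$ so that $A$ is cylindrical over $K_-$ for $t\leq-T+1$. The domain $V=W_0\setminus\big((-T,0]\times Y\big)$ lies in both $W(K_-)$ and $W(K_+)$. Consider the Lagrangian disks
\begin{align*}
\Delta_-&=\big([-T,0]\times K_-\big)\cup\big(\text{core of the $2$-handle}\big)\subset W(K_-),\\
\Delta_+&=\big(A\cap([-T,0]\times Y)\big)\cup\big(\text{core of the $2$-handle}\big)\subset W(K_+).
\end{align*}
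They meet $V$ exactly in their common boundary, and they coincide near it. Choose a diffeomorphism $\Delta_-\to\Delta_+$ that is the identity near the boundary. By the relative Lagrangian neighborhood theorem, it extends to a symplectomorphism $j$ from a neighborhood $\calN$ of $V\cup\Delta_-$ to a neighborhood of $V\cup\Delta_+$, equal to the identity near $V$.

The set $V\cup\Delta_-$ contains the skeleton of $\wh W(K_-)$. The disk $\Delta_\pm$ is disjoint from $Z(K_\pm)\cup\{0\}$, because $A$ misses $\bbR\times\Lambda$. So after shrinking $\calN$, both $Z(K_-)\cap\calN$ and $j^{-1}(Z(K_+))$ lie in the region where $j$ is the identity, and there they agree.
\end{proof}

\begin{prop}\label{factor}
Suppose there is a Lagrangian concordance from $K_-$ to $K_+$ in $\bbR\times(Y\setminus\Lambda)$, where $K_+$ is cancelling and $K_-$ is smoothly isotopic in $Y$ to a cancelling knot. Then there is a contactomorphism $\partial W(K_-)\to S^3$ such that the image $\Lambda'$ of $\Lambda(K_-)$ satisfies $\Lambda\prec\Lambda'\prec\Lambda$. The concatenation of the two concordances is compactly supported Hamiltonian isotopic to $\bbR\times\Lambda$.
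\end{prop}

\begin{proof}
The two handles of $W(K_-)$ cancel smoothly, whatever the framing is. So $\partial W(K_-)\cong S^3$, and Theorem \ref{ball} gives a symplectomorphism $\Psi:\wh W(K_-)\to\bbR^4$. Choose a round ball $B$ about the origin such that $\Psi$ preserves the Liouville forms outside the preimage of the interior of $\frac12B$. We make two adjustments.

First, conjugate $\Psi$ by the Liouville flows and shrink $B$ accordingly. This moves $\Psi^{-1}(B)$ by the backward flow, so we may assume that $\Psi^{-1}(B)$ lies in the set $\calN$ of Lemma \ref{embed}. Second, the point $\Psi(0)$ lies in the interior of $\frac12B$, since the Liouville field vanishes at $0$. Composing $\Psi$ with a symplectomorphism supported in that interior, we may assume that $\Psi$ is the identity near $0$.

Outside $\frac12B$, the map $\Psi$ is the symplectization of a contactomorphism $\partial W(K_-)\to S^3$, which we use to define $\Lambda'$. Thus $C=\Psi(Z(K_-))$ agrees with $\bbR\times\Lambda$ near the origin and with $\bbR\times\Lambda'$ outside $\frac12B$. The push-forward of the Liouville form under $\Psi$ is $\lambda_0+dF$, where $F$ vanishes near the origin and is constant outside $\frac12B$. So $-F$ is a primitive of $\lambda_0|_C$, and $C$ is a Lagrangian concordance from $\Lambda$ to $\Lambda'$.

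For the other direction, let $\Phi$ be given by Lemma \ref{top} for $K_+$, and consider the symplectic embedding
$$g=\Phi\circ j\circ\Psi^{-1}:B\to\bbR^4 .$$
It is the identity near the origin, and $g^{-1}(\bbR\times\Lambda)=C\cap B$. The maps $g_r(x)=g(rx)/r$, for $0<r\leq1$, are symplectic embeddings of $B$. All of them are the identity on a fixed neighborhood of the origin, and for small $r$ they equal the inclusion. Since $B$ is simply connected, this isotopy is generated by Hamiltonians that vanish near the origin. Extend these Hamiltonians with compact support. We get a compactly supported Hamiltonian diffeomorphism $\psi$ of $\bbR^4\setminus\{0\}=\bbR\times S^3$ that agrees with $g$ on $B$.

Let $L=\psi^{-1}(\bbR\times\Lambda)$. It is a union of cylinders, it agrees with $\bbR\times\Lambda$ at both ends, and $L\cap B=C\cap B$. In particular, it agrees with $\bbR\times\Lambda'$ on the shell $B\setminus\frac12B$. Let $C'$ be the part of $L$ outside $\frac12B$, continued inward by $\bbR\times\Lambda'$. Because $\psi$ is Hamiltonian with compact support, $\lambda_0|_L$ has a primitive that vanishes on both ends. On $L\cap B$ this primitive equals $-F$, so it is constant on the shell. Hence $C'$ is a Lagrangian concordance from $\Lambda'$ to $\Lambda$, and $L$ is the concatenation of $C$ and $C'$.
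\end{proof}

\begin{thm}\label{hyp}
For every nonempty Legendrian link $\Lambda\subset S^3$, there are infinitely many smoothly distinct hyperbolic Legendrian links $\Lambda'$ with Lagrangian concordances $C$ from $\Lambda$ to $\Lambda'$ and $C'$ from $\Lambda'$ to $\Lambda$ whose concatenation is compactly supported Hamiltonian isotopic to $\bbR\times\Lambda$.
\end{thm}

\begin{proof}
Let $K$ be given by Lemma \ref{knot}, and let $K_0$ be a cancelling knot homotopic to $K$ in $Y\setminus\Lambda$. By Legendrian approximation we may take both knots to be Legendrian, with $K_0$ still cancelling. The sphere $S$ lies in $Y\setminus\Lambda$, so Lemma \ref{bulb} shows that $K$ and $K_0$ are smoothly concordant in $Y\setminus\Lambda$.

Apply Proposition \ref{approx} to the contact manifold $Y\setminus\Lambda$. For every large $m$, we get a Lagrangian concordance from an $m$-fold stabilization $K^m$ of $K$ to a stabilization of $K_0$. We place the zigzags of the latter away from $S$, so that it is cancelling. The knot $K^m$ has the smooth type of $K$, so Proposition \ref{factor} applies by Lemma \ref{knot}(1). It gives a link $\Lambda'_m$ and the required concordances.

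The exterior of $\Lambda'_m$ is obtained from the exterior of $\Lambda\cup K$ in $Y$ by filling the torus around $K$. The slope is one less than the contact framing of $K^m$, so different values of $m$ give different slopes. By Lemma \ref{knot}(3) and Theorem \ref{thurston}, the links $\Lambda'_m$ are hyperbolic for large $m$, and infinitely many of them are smoothly distinct.
\end{proof}

Call $\Lambda'$ a {\bf cross-section} of a filling if the filling agrees with $\bbR\times\Lambda'$ near some level $\{t\}\times S^3$.

\begin{cor}\label{fillings}
Let $\Lambda$, $\Lambda'$ and $C$ be as in Theorem \ref{hyp}. Every exact Lagrangian filling of $\Lambda$ is exact Lagrangian isotopic to one with cross-section $\Lambda'$. Moreover, concatenation with $C$ injects the exact Lagrangian isotopy classes of fillings of $\Lambda$ into those of $\Lambda'$. In particular, the disk filling of $U$ and each of the $C_n$ fillings of the $(2,n)$ torus link have, up to isotopy, infinitely many hyperbolic cross-sections.
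\end{cor}

\begin{proof}
Concatenate a filling $L$ of $\Lambda$ with $C$ and then with $C'$. The result has cross-section $\Lambda'$, and it is isotopic to $L$ by Theorem \ref{hyp}. So on isotopy classes, concatenation with $C'$ is a left inverse of concatenation with $C$.
\end{proof}

Finally, we take $\Lambda$ to be empty.

\begin{thm}\label{mazur}
Let $K\subset S^1\times S^2$ be any knot that generates the fundamental group. For every sufficiently negative framing, the contractible manifold obtained from $S^1\times B^3$ by attaching a $2$-handle along $K$ has a Weinstein structure that embeds symplectically in $\bbR^4$. Consequently, infinitely many hyperbolic integral homology spheres are hypersurfaces of contact type in $\bbR^4$.
\end{thm}

\begin{proof}
Make $K$ Legendrian. It is homotopic to a cancelling knot. By Lemma \ref{bulb} and Proposition \ref{approx}, for every large $m$ some $m$-fold stabilization $K^m$ is Lagrangian concordant to a cancelling knot. The domains $W(K^m)$ realize all sufficiently negative framings. By Lemmas \ref{top} and \ref{embed}, the map $\Phi\circ j$ embeds a neighborhood of the skeleton of $W(K^m)$ symplectically in $\bbR^4$. This neighborhood contains the image of $W(K^m)$ under a backward Liouville flow. That image is a Weinstein domain, so its boundary becomes a hypersurface of contact type.

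By Theorem \ref{myers}(1), we may choose $K$ with excellent exterior. The boundaries $\partial W(K^m)$ are then Dehn fillings of this exterior along distinct slopes. They bound contractible manifolds, so they are integral homology spheres. Theorem \ref{thurston} finishes the proof.
\end{proof}

\end{document}
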